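\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathcal K}
\newcommand{\Hm}{\mathcal H^1}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\erfc}{erfc}
\DeclareMathOperator{\dist}{dist}

\title[Counting statistics up to the edge]{An area law up to the edge for counting statistics of random normal matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the number $N_A^{(n)}$ of eigenvalues of an $n\times n$ random normal matrix that lie in a set $A$. For every confining potential $Q$ of class $C^2$ and every set $A\subset\C$ of locally finite perimeter, we prove that
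\[
\lim_{n\to\infty}\frac{\Var N_A^{(n)}}{\sqrt n}=\frac1{2\pi\sqrt\pi}\int_{\partial_*A\cap S}\Theta_S\sqrt{\Delta Q}\,d\Hm,
\]
where $\Theta_S$ is the Lebesgue density of the droplet $S$. Marzo, Molag and Ortega-Cerd\`a obtained this for real analytic, strictly subharmonic potentials and sets compactly contained in the bulk. Here $A$ may cross or follow the edge, and nothing is assumed about the droplet. In the same generality we prove a Szeg\H{o} type formula, which gives the limits of all higher cumulants and of the entanglement entropy. The proof rests on an off-diagonal inequality for the correlation kernel that does not depend on the potential, and on a short proof of edge universality for $C^2$ potentials.
\end{abstract}

\maketitle

\section{Introduction}

The eigenvalues of the \emph{random normal matrix} model with potential $Q:\C\to\R$ have the joint law
\[
\frac1{Z_n}\prod_{i<j}|z_i-z_j|^2\prod_{j=1}^ne^{-nQ(z_j)}\,dA(z_j),\qquad dA(z)=\frac{dx\,dy}{\pi},\quad z=x+iy.
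\]
Our only standing assumptions are
\begin{equation}\label{eq:Q}
Q\in C^2(\C),\qquad \liminf_{|z|\to\infty}\frac{Q(z)}{\log|z|^2}>1 .
\end{equation}
The eigenvalues form a determinantal process. Its \emph{correlation kernel} $\K_n$ is the kernel of the orthogonal projection $P_n$ of $L^2=L^2(\C,dA)$ onto
\[
\mathcal W_n=\{pe^{-nQ/2}: p\text{ a polynomial of degree}<n\}.
\]
Their limiting distribution is $\Delta Q\,\one_S\,dA$, where $\Delta=\partial\bar\partial$ is a quarter of the usual Laplacian. The support $S$ of this measure is a compact set, the \emph{droplet} \cite{SaTo,HeMa}.

For a Borel set $A$, let $N_A^{(n)}$ be the number of eigenvalues in $A$, and let $T_A=P_n\one_AP_n$, regarded as an operator on $\mathcal W_n$. Then $N_A^{(n)}$ has the law of a sum of independent Bernoulli variables whose parameters are the eigenvalues of $T_A$ \cite{HKPV}. In particular, the \emph{number variance} is
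\begin{equation}\label{eq:var}
\Var N_A^{(n)}=\tr T_A(1-T_A)=\int_A\int_{A^c}|\K_n(z,w)|^2\,dA(w)\,dA(z).
\end{equation}
We write $\Theta_X(z)=\lim_{r\to0}|X\cap B(z,r)|/|B(z,r)|$ for the density of a set $X$ at $z$. The measure theoretic boundary $\partial_*A$ consists of the points where $A$ has neither density $0$ nor density $1$, and $\Hm$ denotes length (Hausdorff) measure.

Rider \cite{Rider} found the asymptotics of \eqref{eq:var} for annuli and sectors in the Ginibre ensemble $Q=|z|^2$. Centered discs in rotation invariant models are treated in \cite{LMS,FeLa,Charlier,AkByEb}, rough sets in the Ginibre ensemble in \cite{Lin,LeMaOC}, and smooth convex sets for non-radial potentials in \cite{AkDuMo}. The most general result we know of is due to Marzo, Molag and Ortega-Cerd\`a \cite[Theorem 1.1]{MMO}. They assume that $Q$ is real analytic in $\mathring S$ and that $\Delta Q>0$ on $S$, and they prove
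\begin{equation}\label{eq:MMO}
\lim_{n\to\infty}\frac{\Var N_A^{(n)}}{\sqrt n}=\frac1{2\pi\sqrt\pi}\int_{\partial_*A}\sqrt{\Delta Q}\,d\Hm\qquad\text{for Borel sets }A\Subset\mathring S.
\end{equation}
We remove the analyticity, the positivity of $\Delta Q$, and the restriction to the bulk. Put
\[
\Gamma_A=\partial_*A\cap S\cap\{\Delta Q>0\}.
\]

\begin{theorem}\label{thm:var}
Let $Q$ satisfy \eqref{eq:Q}, and let $A\subset\C$ be a Borel set of locally finite perimeter. Then $\Theta_S$ exists and belongs to $\{0,\frac12,1\}$ at $\Hm$-almost every point of $\Gamma_A$, and
\begin{equation}\label{eq:main}
\lim_{n\to\infty}\frac{\Var N_A^{(n)}}{\sqrt n}=\frac1{2\pi\sqrt\pi}\int_{\Gamma_A}\Theta_S\sqrt{\Delta Q}\,d\Hm .
\end{equation}
If instead $A$ is a Borel set whose perimeter is not locally finite in $\mathring S\cap\{\Delta Q>0\}$, then the limit is $+\infty$.
\end{theorem}

The two statements together contain \eqref{eq:MMO}, because a bounded set has finite perimeter exactly when $\Hm(\partial_*A)<\infty$ (Federer's criterion). The droplet may have singular boundary points and infinitely many components, and it need not equal the predroplet. No rate of convergence is possible for this class of sets, even in the bulk of the Ginibre ensemble; see Remark \ref{rem:rate}.

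The variance is only one spectral statistic of $T_A$, and our second theorem treats the others. For these it matters on which side of $\partial_*A$ the droplet lies, so we define
\[
\ell_-(A)=\int_{\Gamma_A}\Theta_{S\cap A}\sqrt{\Delta Q}\,d\Hm,\qquad
\ell_+(A)=\int_{\Gamma_A}\Theta_{S\setminus A}\sqrt{\Delta Q}\,d\Hm .
\]
We shall see that both densities belong to $\{0,\frac12\}$ almost everywhere on $\Gamma_A$. Let
\[
E(t)=\frac12\erfc(t)=\frac1{\sqrt\pi}\int_t^\infty e^{-s^2}ds .
\]

\begin{theorem}\label{thm:szego}
Let $Q$ satisfy \eqref{eq:Q}, and let $A\subset\C$ be a Borel set of locally finite perimeter. Let $g:[0,1]\to\C$ be continuous with $|g(\lambda)|\le C(\lambda(1-\lambda))^\alpha$, where $\alpha=\frac12$. Then
\begin{equation}\label{eq:szego}
\lim_{n\to\infty}\frac{\tr g(T_A)}{\sqrt n}
=\frac{\sqrt2}{\pi}\Big(\ell_-(A)\int_{-\infty}^0g(E(t))\,dt+\ell_+(A)\int_0^\infty g(E(t))\,dt\Big).
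\end{equation}
If each bounded part of $\partial A$ can be covered by $\mathcal O(1/r)$ discs of radius $r$ as $r\to0$, then any $\alpha>0$ is allowed.
\end{theorem}

Denote the right-hand side of \eqref{eq:szego} by $\mathcal L_A(g)$. The $m$th cumulant $\kappa_m(\lambda)$ of a Bernoulli variable with parameter $\lambda$ is a polynomial. For $m\ge2$ it vanishes at $0$ and $1$ and satisfies $\kappa_m(1-\lambda)=(-1)^m\kappa_m(\lambda)$. The following is therefore immediate.

\begin{corollary}\label{cor:fcs}
Let $Q$ satisfy \eqref{eq:Q} and let $A$ have locally finite perimeter.
\begin{enumerate}
\item For $m\ge2$, the $m$th cumulant of $N_A^{(n)}$ equals
\[
\frac{\sqrt{2n}}{\pi}\big(\ell_+(A)+(-1)^m\ell_-(A)\big)\int_0^\infty\kappa_m(E(t))\,dt+o(\sqrt n).
\]
In particular $N_A^{(n)}$ is asymptotically normal when \eqref{eq:main} is positive.
\item For $s\in\R$ and $g_s(\lambda)=\log(1-\lambda+e^s\lambda)-s\lambda$,
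\[
\log\mathbb E\exp\big(s(N_A^{(n)}-\mathbb EN_A^{(n)})\big)=\mathcal L_A(g_s)\sqrt n+o(\sqrt n).
\]
\item The entanglement entropy $\tr g(T_A)$, where $g(\lambda)=-\lambda\log\lambda-(1-\lambda)\log(1-\lambda)$, equals $\mathcal L_A(g)\sqrt n+o(\sqrt n)$. The same holds for the R\'enyi entropies of order at least $\frac12$.
\end{enumerate}
\end{corollary}

Thus at order $\sqrt n$ the odd cumulants come only from the part of $\partial_*A$ that lies on $\partial S$.

Formulas like \eqref{eq:szego} are known for regular sets in models without an edge. They are due to Oldfield \cite{Oldfield} for the Fock space, to Charles and Estienne \cite{ChEs} for positive line bundles (see also \cite{Apredoaei}), and to Leschke, Sobolev and Spitzer \cite{LSS} for Landau levels. Camper and Guan \cite{CaGu} recently studied certain rough sets in the Fock space. To our knowledge, \eqref{eq:szego} is new for general sets of finite perimeter even in the bulk of the Ginibre ensemble.

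The method also applies to microscopic dilations of the droplet, which were considered in \cite{LMS,AkByEb,AkDuMo,MMO}. At points where $\Delta Q>0$ we use the notation
\[
\tau(\zeta)=\sqrt{2\Delta Q(\zeta)},\qquad r_n(\zeta)=\frac1{\tau(\zeta)\sqrt n}.
\]
Suppose that $S$ is the closure of an open set with $C^2$ boundary and outer unit normal $\nu$, and that $\Delta Q>0$ on $\partial S$. Let $A_n(\delta)$ coincide with $S$ outside a fixed tubular neighborhood of $\partial S$, and with $\{\zeta+s\nu(\zeta):\zeta\in\partial S,\ s\le\delta r_n(\zeta)\}$ inside it.

\begin{theorem}\label{thm:edge}
Let $Q$ satisfy \eqref{eq:Q}, and let $S$ be as just described. Then, locally uniformly in $\delta\in\R$,
\[
\lim_{n\to\infty}\frac{\Var N^{(n)}_{A_n(\delta)}}{\sqrt n}=\frac1{\sqrt2\,\pi}\int_\delta^\infty E(t)E(-t)\,dt\int_{\partial S}\sqrt{\Delta Q}\,d\Hm .
\]
\end{theorem}

For real analytic $Q$ and simply connected $S$, Theorem 1.2 in the arXiv version of \cite{MMO} states this formula with $|\phi'|\,d\Hm$ in place of $d\Hm$, where $\phi$ maps $S^c$ conformally onto the exterior of the unit disc. The factor $|\phi'|$ should not be there. Indeed, for $Q=|z|^2/R^2$ the variance is independent of $R$ by scaling, whereas $\int_{\partial S}\sqrt{\Delta Q}\,|\phi'|\,d\Hm=2\pi/R$.

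Under \eqref{eq:Q} no asymptotic expansion of $\K_n$ is available, and we replace it by two lemmas. Let $\check Q$ be the obstacle function (see Section \ref{sec:kernels}) and put $u=Q-\check Q$. For a closed interval $I\subset\R$, possibly unbounded or a single point, define
\begin{equation}\label{eq:KI}
K_I(z,w)=\frac1{2\sqrt\pi}\int_Ie^{it\Im(z-w)}e^{-\frac12(\Re z-t)^2-\frac12(\Re w-t)^2}\,dt .
\end{equation}
Up to a dilation and a cocycle, $K_\R$ is the Ginibre kernel and $K_{(-\infty,0]}$ is the error function kernel. Bounded intervals give the kernels studied in \cite{AKMW}.

\begin{lemma}\label{lem:local}
Let $Q$ satisfy \eqref{eq:Q}. Let $\zeta_n\to\zeta$ with $\Delta Q(\zeta)>0$, let $|\nu|=1$, and put $r_n=r_n(\zeta)$ and $\Phi_n(z)=\zeta_n+r_n\nu z$. Suppose that
\begin{equation}\label{eq:hyp}
nu(\Phi_n(z))\to\dist(\Re z,I)^2\qquad\text{locally uniformly on }\C.
\end{equation}
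Then there are continuous unimodular functions $c_n$ such that
\[
\hat\K_n(z,w):=r_n^2\,c_n(z)\overline{c_n(w)}\,\K_n(\Phi_n(z),\Phi_n(w))\to K_I(z,w)
\]
locally uniformly on $\C^2$. The corresponding projections converge strongly on $L^2$.
\end{lemma}

By Lemma \ref{lem:blowup}, condition \eqref{eq:hyp} holds with $I=(-\infty,0]$ at any point with $\Delta Q>0$ near which $S$ is one side of a $C^1$ curve. So the error function kernel is universal for $C^2$ potentials, which is the case $d=1$ of a conjecture of Molag \cite[Conjecture 1]{Molag}. For real analytic potentials and boundaries this was proved by Hedenmalm and Wennman \cite{HeWe} and, allowing several components, by Cronvall and Wennman \cite{CrWe}. Bulk universality at low regularity is due to Berman \cite{Berman}. The first half of our proof, a normal families and Paley--Wiener argument, follows \cite{AKM,CrWe}. The new half is the lower bound. We move a bounded amount of the mass of $n\Delta\check Q$ from the droplet to a large microscopic disc, and this makes H\"ormander's estimate usable at the edge.

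The second lemma controls correlations at distances much larger than $n^{-1/2}$, which decay only slowly along the edge.

\begin{lemma}\label{lem:chordal}
For all $n\ge1$, $\zeta\in\C$ and $r>0$,
\[
\int_\C\int_\C\frac{r^2|z-w|^2\,|\K_n(z,w)|^2}{(r^2+|z-\zeta|^2)(r^2+|w-\zeta|^2)}\,dA(z)\,dA(w)\le\frac n{n+1}.
\]
\end{lemma}

The proof is a dimension count that uses no property of the weight. Off-diagonal estimates for general measures have been obtained by Finski \cite{Finski}; what we need is the uniformity in $\zeta$ and $r$.

Sections \ref{sec:kernels} and \ref{sec:BV} contain preliminaries on the kernel and on sets of finite perimeter. There we also show that \eqref{eq:hyp} holds at almost every relevant point of $\partial_*A$. Lemmas \ref{lem:local} and \ref{lem:chordal} are proved in Section \ref{sec:key}, Theorems \ref{thm:var} and \ref{thm:szego} in Section \ref{sec:main}, and Theorem \ref{thm:edge} in Section \ref{sec:edge}. Constants $C,c>0$ never depend on $n$.

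\section{Correlation kernels and the obstacle function}\label{sec:kernels}

The obstacle function $\check Q$ is the largest subharmonic minorant of $Q$ that is at most $\log|z|^2+\mathcal O(1)$ at infinity. We use the following standard facts, valid under \eqref{eq:Q} \cite{SaTo,HeMa}. The function $\check Q$ is locally $C^{1,1}$, is harmonic off $S$, and equals $\log|z|^2+\mathcal O(1)$ at infinity. The \emph{predroplet} $S^*=\{u=0\}$ is compact and contains $S$, and
\begin{equation}\label{eq:obstacle}
u\ge0,\qquad\Delta u=\Delta Q\,\one_{S^c}\quad\text{a.e.}
\end{equation}

Call a point $\zeta$ \emph{void} if $\zeta\notin S^*$ or $\Delta Q(\zeta)\le0$. The next estimates are well known (cf.\ \cite{AHM}), and we recall the proof.

\begin{lemma}\label{lem:pointwise}
For $F\in\mathcal W_n$ and $z\in\C$ we have
\begin{equation}\label{eq:pointwise}
|F(z)|^2\le Cn\,e^{-nu(z)}\|F\|^2,\qquad\text{and hence}\qquad\K_n(z,z)\le Cn\,e^{-nu(z)}.
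\end{equation}
If $\zeta$ is void and $z_n\to\zeta$, then $\K_n(z_n,z_n)=o(n)$.
\end{lemma}

\begin{proof}
Let $F=pe^{-nQ/2}$ have norm $1$. If $M\ge0$ and $\Delta Q\le M$ on $B(z,R/\sqrt n)$, then the logarithm of $w\mapsto|F(w)|^2e^{nM|w-z|^2}$ is subharmonic on this disc. The mean value inequality gives
\begin{equation}\label{eq:mean}
|F(z)|^2\le nR^{-2}e^{MR^2}.
\end{equation}
Taking $R=1$ we get $\log|p|^2-n\check Q\le\log(Cn)$ on $S$. The left side is subharmonic off $S$ and tends to $-\infty$ at infinity, so the inequality holds everywhere. This is \eqref{eq:pointwise}, which also gives the last claim if $\zeta\notin S^*$. If $\Delta Q(\zeta)\le0$, apply \eqref{eq:mean} at $z_n$ with $M=R^{-2}$, let $n\to\infty$, and then let $R\to\infty$.
\end{proof}

We need H\"ormander's estimate \cite[Section 4.2]{Hormander} in the following form. Let $\omega\in C_c^\infty(\C)$, and let $\psi$ be continuous and subharmonic on $\C$ with $\Delta\psi\ge c>0$ near the support of $\omega$. Then $\bar\partial v=\omega$ has a solution with
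\begin{equation}\label{eq:hormander}
\int_\C|v|^2e^{-\psi}dA\le\frac1c\int_\C|\omega|^2e^{-\psi}dA .
\end{equation}
(The usual statement has $\psi$ smooth and strictly subharmonic and $|\omega|^2e^{-\psi}/\Delta\psi$ on the right. Apply it to a mollification of $\psi$ plus $\epsilon|z|^2$, and take a weak limit in $L^2_{\rm loc}$.)

We now describe the limiting kernels. For $\varphi\in L^2(\R)$ put
\[
U\varphi(z)=(2\sqrt\pi)^{-1/2}\int_\R\varphi(t)e^{ity}e^{-\frac12(x-t)^2}dt .
\]
This is the Bargmann transform \cite{Bargmann}, up to a dilation and a unimodular factor. It maps $L^2(\R)$ isometrically onto $\{fe^{-x^2/2}\in L^2:f\text{ entire}\}$. The kernel $K_I$ is that of the projection $\Pi_I=U\one_IU^*$ onto $\mathcal F_I=U(L^2(I))$. By Plancherel's theorem in $y$, the operator $U^*\one_{\{x<\delta\}}U$ is multiplication by $E(t-\delta)$. Hence, for $k\ge1$, the kernel $M$ of $(\Pi_I\one_{\{x<\delta\}})^{k-1}\Pi_I$ is given by \eqref{eq:KI} with an extra factor $E(t-\delta)^{k-1}$. Define
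\[
\Lambda_k^{I,\delta}(L)=\frac1\pi\int_{-\infty}^\delta\int_{\Re w>\delta,\ |w-x|\le L}M(x,w)\overline{K_I(x,w)}\,dA(w)\,dx .
\]

\begin{lemma}\label{lem:model}
We have $|\Lambda_k^{I,\delta}(L)|\le1$ and
\[
\lim_{L\to\infty}\Lambda_k^{I,\delta}(L)=\frac1{2\pi}\int_IE(t-\delta)^k\big(1-E(t-\delta)\big)\,dt .
\]
\end{lemma}

\begin{proof}
Plancherel's theorem gives
\[
\int_\R(M\overline{K_I})(x,x'+iy')\,dy'=\frac12\int_IE(t-\delta)^{k-1}e^{-(x-t)^2-(x'-t)^2}dt .
\]
Integrating over $x<\delta<x'$ and dividing by $\pi^2$ yields the stated value for $L=\infty$. The same computation for $|M|^2$ and $|K_I|^2$, together with the Cauchy--Schwarz inequality, shows that the integral converges absolutely, with the bound $\frac1{2\pi}\int_\R E(1-E)$. Finally,
\begin{equation}\label{eq:const}
\int_\R E(1-E)\,dt=\tfrac12\mathbb E|X-X'|=\frac1{\sqrt{2\pi}},
\end{equation}
where $X,X'$ are independent centered Gaussians of variance $\frac12$.
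\end{proof}

\section{Sets of finite perimeter}\label{sec:BV}

Let $A$ be a bounded Borel set of finite perimeter. By the theorems of De Giorgi and Federer \cite[Section 3.5]{AmFuPa}, the measure $\mu_A=\Hm|_{\partial_*A}$ is finite and $\nabla\one_A=-\nu\mu_A$. Here $\nu$ is the outer unit normal, which we regard as a complex number. Moreover, for $\mu_A$-a.e.\ $\zeta$, as $r\to0$,
\begin{equation}\label{eq:DG}
\one_A(\zeta+r\nu z)\to\one_{\{x<0\}}\ \text{ in }L^1_{\rm loc},\qquad
r^{-1}\mu_A(\zeta+r\nu\,\cdot\,)\to\Hm|_{i\R}\ \text{ vaguely}.
\end{equation}
We also use the Sobolev--Poincar\'e inequality \cite[Section 3.4]{AmFuPa}: if $a_B$ is the mean of $\one_A$ on a disc $B$, then
\begin{equation}\label{eq:SP}
\|\one_A-a_B\|_{L^2(B)}\le C\mu_A(B).
\end{equation}
The next two lemmas turn integrals over $A\times A^c$ into integrals over $\partial_*A$. The first is a classical Riesz potential estimate.

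\begin{lemma}\label{lem:riesz}
Let $\mathcal R(z,s)=\int_{B(z,s)}|z-\zeta|^{-1}d\mu_A(\zeta)$. For almost all $z,w$,
\[
|\one_A(z)-\one_A(w)|\le C\big(\mathcal R(z,2|z-w|)+\mathcal R(w,2|z-w|)\big).
\]
\end{lemma}

\begin{proof}
If $B'\subset B$ are discs of radii $s/2$ and $s$, then $|a_{B'}-a_B|\le C\mu_A(B)/s$ by \eqref{eq:SP}. Summing over the discs $B(z,2^{-j}s)$ gives $|\one_A(z)-a_{B(z,s)}|\le C\mathcal R(z,s)$ at Lebesgue points. Apply both inequalities to $B(w,d)\subset B(z,2d)$, where $d=|z-w|$.
\end{proof}

\begin{lemma}\label{lem:slice}
For a bounded Borel function $G$ of compact support in $\C^2$,
\begin{multline*}
\int_A\int_{A^c}G(z,w)\,dA(w)\,dA(z)\\
=\frac1\pi\int\!\int_\C\int_0^1\Re\big(h\overline{\nu(\zeta)}\big)\one_A(\zeta-th)\,G(\zeta-th,\zeta+(1-t)h)\,dt\,dA(h)\,d\mu_A(\zeta).
\end{multline*}
\end{lemma}

\begin{proof}
Let $G_1\in C^1_c(\C^2)$ and $g_h(z)=G_1(z,z+h)$. By the Gauss--Green formula,
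\begin{align*}
\int_\C\big(\one_A(z)-\one_A(z+h)\big)g_h(z)\,dA(z)&=\int_A\big(g_h(z)-g_h(z-h)\big)\,dA(z)\\
&=\frac1\pi\int_0^1\!\!\int\Re(h\bar\nu)\,g_h(\zeta-th)\,d\mu_A(\zeta)\,dt .
\end{align*}
After integration in $h$, both sides are integrals of $G_1$ against locally finite signed measures on $\C^2$. These measures agree, so the identity extends to bounded Borel functions $G_1$ of compact support. Take $G_1(z,w)=\one_A(z)G(z,w)$.
\end{proof}

Next we find the shape of the droplet at typical points of $\partial_*A$. We use Caffarelli's convexity theorem \cite{Caffarelli}, \cite[Theorem 5.1]{PSU}: a nonnegative function $v$ on the plane with bounded second derivatives and $\Delta v=\frac12\one_{\{v>0\}}$ is convex. The lemma below is a form of Caffarelli's alternative between regular and singular points (cf.\ \cite{Blank} for non-smooth data), which in our situation has a direct proof.

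\begin{lemma}\label{lem:blowup}
Let $\zeta\in S^*$, $\Delta Q(\zeta)>0$ and $|\nu|=1$. Suppose that
\begin{equation}\label{eq:tangent}
\dist(\zeta+is\nu,S^*)=o(|s|)\qquad\text{as }s\to0,\ s\in\R .
\end{equation}
Then there is an interval $I\in\{\R,(-\infty,0],[0,\infty),\{0\}\}$ such that \eqref{eq:hyp} holds with $\zeta_n=\zeta$, and $\one_S(\zeta+r\nu z)\to\one_I(x)$ in $L^1_{\rm loc}$ as $r\to0$.
\end{lemma}

\begin{proof}
Put $u_r(z)=u(\zeta+r\nu z)/(\tau(\zeta)r)^2$, so that $u_{r_n}=nu\circ\Phi_n$. These functions vanish at $0$ together with their gradients, and their second derivatives are uniformly bounded on $B(0,1/r)$. Hence each sequence $r_j\to0$ has a subsequence along which $u_{r_j}$ converges locally uniformly. By \eqref{eq:obstacle}, the limit $v$ satisfies the hypotheses of the convexity theorem. By \eqref{eq:tangent} it vanishes on $i\R$. A convex function that is constant on a line is constant on all parallel lines, so $v$ depends only on $x$. Therefore
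\[
v(z)=\dist(x,I)^2
\]
for a closed interval $I$ with endpoints $-\infty\le a\le0\le b\le\infty$.

We show that $b\in\{0,\infty\}$ and that $b$ does not depend on the subsequence. The function $\beta(r)=u_r(1)$ is continuous, and along a subsequence as above,
\begin{equation}\label{eq:beta}
\beta(sr_j)=s^{-2}u_{r_j}(s)\to(1-b/s)_+^2\qquad\text{locally uniformly in }s>0.
\end{equation}
In particular its cluster values at $0$ lie in $[0,1]$. Suppose that it has no limit. Then there are $0<\gamma<\gamma'<1$ and $r_j'<r_j\to0$ such that $\beta(r_j)=\gamma$, $\beta(r_j')=\gamma'$, and $\beta\ge\gamma$ on $[r_j',r_j]$. Pass to a subsequence for which \eqref{eq:beta} holds and $r_j'/r_j\to s_0$. Since $\gamma\ne\gamma'$, we have $s_0<1$. Since $(1-b)_+^2=\gamma$, we have $0<b<1$. For $s_0<s<1$ we obtain $\gamma\le(1-b/s)_+^2<\gamma$, which is absurd. So $\beta$ has a limit, and this limit equals $(1-b/s)^2_+$ for all $s>0$. Either it is $1$ and $b=0$, or it is $0$ and $b=\infty$. The same argument applies to $a$. Thus $u_r\to\dist(x,I)^2$ as $r\to0$, with $I$ as claimed.

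Taking Laplacians and using \eqref{eq:obstacle}, we find that $\one_S(\zeta+r\nu z)\to\one_I(x)$ in the weak-star sense. For indicator functions this implies convergence in $L^1_{\rm loc}$.
\end{proof}

We call a point \emph{flat} if it satisfies the hypotheses of Lemma \ref{lem:blowup}, and we write $I(\zeta)$ for the resulting interval.

\begin{corollary}\label{cor:typical}
$\mu_A$-almost every point $\zeta$ is either void, or flat with $\nu=\nu(\zeta)$. In the second case $\Theta_{S\cap A}(\zeta)$ is $\frac12$ if $I(\zeta)\supset(-\infty,0]$ and $0$ otherwise, while $\Theta_{S\setminus A}(\zeta)$ is $\frac12$ if $I(\zeta)\supset[0,\infty)$ and $0$ otherwise.
\end{corollary}

\begin{proof}
By the Besicovitch differentiation theorem, $\mu_A$-a.e.\ $\zeta\in S^*$ satisfies both \eqref{eq:DG} and $\mu_A(B(\zeta,r)\setminus S^*)=o(r)$. For fixed $c>0$ and small $s\neq0$, the disc $B(\zeta+is\nu,c|s|)$ has $\mu_A$-measure at least $c|s|$ by \eqref{eq:DG}, so it meets $S^*$. This is \eqref{eq:tangent}. The densities are read off from \eqref{eq:DG} and Lemma \ref{lem:blowup}.
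\end{proof}

\section{Proof of Lemma \ref{lem:local} and Lemma \ref{lem:chordal}}\label{sec:key}

We work under the hypotheses of Lemma \ref{lem:local}. Note that $nr_n^2\Delta Q(\zeta)=\frac12$ and $\frac12|z|^2=x^2-\frac12\Re z^2$. By Taylor's formula there are holomorphic polynomials $\gamma_n$ of degree at most two such that, locally uniformly,
\[
q_n:=nQ\circ\Phi_n-2\Re\gamma_n\to x^2,\qquad\Delta q_n\to\tfrac12 .
\]
By \eqref{eq:hyp}, the subharmonic functions $\check q_n=n\check Q\circ\Phi_n-2\Re\gamma_n\le q_n$ converge locally uniformly to
\[
\check q(z)=x^2-\dist(x,I)^2 .
\]
Put $c_n=e^{-i\Im\gamma_n}$. The unitary map $F\mapsto r_nc_n\,F\circ\Phi_n$ takes $\mathcal W_n$ onto
\[
\hat{\mathcal W}_n=\{fe^{-q_n/2}:fe^{\gamma_n}\text{ is a polynomial of degree}<n\}.
\]
The projection $\hat P_n$ onto this space has kernel $\hat\K_n$, and \eqref{eq:pointwise} becomes
\begin{equation}\label{eq:growth}
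|f|^2\le Ce^{\check q_n}\|fe^{-q_n/2}\|^2\qquad\text{for }fe^{-q_n/2}\in\hat{\mathcal W}_n .
\end{equation}

\begin{lemma}\label{lem:weak}
If $F_n\in\hat{\mathcal W}_n$ is a bounded sequence in $L^2$, then each of its weak limit points belongs to $\mathcal F_I$.
\end{lemma}

\begin{proof}
By \eqref{eq:growth} and Montel's theorem, a weak limit point has the form $fe^{-x^2/2}$ with $f$ entire and $|f|^2\le Ce^{\check q}$. It therefore equals $U\varphi$ for some $\varphi\in L^2(\R)$. Suppose that $b=\sup I$ is finite. By Plancherel's theorem,
\begin{equation}\label{eq:lines}
\int_\R|f(z)e^{-bz}|^2\,dy=\sqrt\pi\int_\R|\varphi(t)|^2e^{2(t-b)x-t^2}\,dt<\infty .
\end{equation}
For $x\ge b$ we have $\check q=2bx-b^2$, so $f(z)e^{-bz}$ is bounded in this half-plane. It is thus the Poisson integral of its values on the line $x=b$, and \eqref{eq:lines} stays bounded as $x\to+\infty$. This forces $\varphi=0$ a.e.\ on $(b,\infty)$. The left endpoint is treated in the same way.
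\end{proof}

\begin{lemma}\label{lem:strong}
For every $F\in\mathcal F_I$ we have $\dist(F,\hat{\mathcal W}_n)\to0$ in $L^2$.
\end{lemma}

\begin{proof}
We may assume that $I$ is not a point. By density we may also assume that $F=fe^{-x^2/2}=U\varphi$ with $\varphi\in C_c^\infty(\mathring I)$.

\emph{Decay of $f$.} Choose $d>0$ such that $[t-d,t+d]\subset I$ for all $t$ in the support of $\varphi$. For these $t$ we have $(x-t)^2-\dist(x,I)^2\ge2d|x-t|-d^2$. Integrating by parts $N$ times in the definition of $U\varphi$, we obtain for every $N$
\begin{equation}\label{eq:decay}
|f|e^{-\check q/2}=|U\varphi|\,e^{\frac12\dist(x,I)^2}\le C_N(1+|y|)^{-N}(1+|x|)^Ne^{-d|x|}.
\end{equation}
So $|f|^2e^{-\check q}$ decays faster than any power of $|z|$.

\emph{A disc on which $\check q_n=q_n$.} Fix $t_0$ and $0<\rho\le1$ with $[t_0-2\rho,t_0+2\rho]\subset I$, and put $D=B(t_0,\rho)$. For large $n$ we have $\Delta q_n\ge\frac14$ and $q_n-\check q_n<\rho^2/4$ on $B(t_0,2\rho)$. Suppose that $q_n>\check q_n$ at some $z_0\in D$. Then $q_n-\check q_n-\frac14|z-z_0|^2$ is subharmonic on $B(z_0,\rho)\cap\{q_n>\check q_n\}$, positive at $z_0$, and nonpositive on the boundary of that set. This is impossible. Hence $\check q_n=q_n$ and $\Delta\check q_n\ge\frac14$ on $D$.

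\emph{Spreading the mass.} For $L\ge1$, let $h=0$ outside $B(t_0,2L)$, and inside this disc let
\[
h(z)=\int_{|z-t_0|}^{2L}\Big(\frac{\min(s,\rho)^2}2-\frac{\rho^2s^2}{8L^2}\Big)\frac{ds}s .
\]
Then $h\in C^{1,1}(\C)$ and
\[
0\le h\le\frac{\rho^2}2\log\frac{2L}\rho,\qquad\Delta h=\frac{\rho^2}{16L^2}\one_{B(t_0,2L)}-\frac14\one_D .
\]
Consequently $\psi_n=\check q_n+h$ is subharmonic on $\C$, with $\Delta\psi_n\ge\rho^2/(16L^2)$ on $B(t_0,2L)$.

\emph{The correction.} Let $\chi\in C_c^\infty(B(t_0,2L))$ equal $1$ on $B(t_0,L)$, with $0\le\chi\le1$ and $|\bar\partial\chi|\le1$. Apply \eqref{eq:hormander} with the weight $\psi_n$, and use $1\le e^h\le2L/\rho$. This gives a solution of $\bar\partial v_n=f\bar\partial\chi$ with
\[
\int_\C|v_n|^2e^{-\check q_n}dA\le\frac{32L^3}{\rho^3}\int_{L\le|z-t_0|\le2L}|f|^2e^{-\check q_n}dA .
\]
The function $f_n=\chi f-v_n$ is entire, and $|f_ne^{\gamma_n}|^2e^{-n\check Q\circ\Phi_n}=|f_n|^2e^{-\check q_n}$ is integrable. As $\check Q=\log|z|^2+\mathcal O(1)$, it follows that $f_ne^{\gamma_n}$ is a polynomial of degree less than $n$. Thus $f_ne^{-q_n/2}\in\hat{\mathcal W}_n$. Since $q_n\ge\check q_n$, we conclude that
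\[
\limsup_{n\to\infty}\dist(F,\hat{\mathcal W}_n)\le\|(1-\chi)F\|+\Big(\frac{32L^3}{\rho^3}\int_{|z-t_0|\ge L}|f|^2e^{-\check q}dA\Big)^{1/2}.
\]
By \eqref{eq:decay}, the right side tends to $0$ as $L\to\infty$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:local}]
If $F\in\mathcal F_I$, then $\hat P_nF\to F$ by Lemma \ref{lem:strong}. If $F\perp\mathcal F_I$, then $\|\hat P_nF\|^2=\langle\hat P_nF,F\rangle\to0$ by Lemma \ref{lem:weak}. So $\hat P_n\to\Pi_I$ strongly. The functions $\hat\K_n(z,w)e^{(q_n(z)+q_n(w))/2}$ are entire in $(z,\bar w)$, and they are locally uniformly bounded by \eqref{eq:growth}. Hence $(\hat\K_n)$ is precompact for locally uniform convergence. Testing against compactly supported functions shows that every limit point is $K_I$.
\end{proof}

Since $\|\hat\K_n(\cdot,w)\|^2=\hat\K_n(w,w)\to K_I(w,w)=\|K_I(\cdot,w)\|^2$, we also have
\begin{equation}\label{eq:L2}
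\hat\K_n(\cdot,w)\to K_I(\cdot,w)\quad\text{in }L^2\text{ for every }w\in\C.
\end{equation}

\begin{proof}[Proof of Lemma \ref{lem:chordal}]
Put $a(z)=r(r^2+|z-\zeta|^2)^{-1/2}$ and $b(z)=(z-\zeta)a(z)/r$, so that $|a|^2+|b|^2=1$. The positive operator $X=aP_n\bar a+bP_n\bar b$ has trace $n$. Its range lies in $\{ape^{-nQ/2}:\deg p\le n\}$, so its rank is at most $n+1$. By the Cauchy--Schwarz inequality,
\[
\frac{n^2}{n+1}\le\tr X^2=\int_\C\int_\C\big|a(z)\overline{a(w)}+b(z)\overline{b(w)}\big|^2|\K_n(z,w)|^2\,dA(z)\,dA(w).
\]
By Lagrange's identity, the first factor in the integrand is
\[
1-|a(z)b(w)-b(z)a(w)|^2=1-\frac{r^2|z-w|^2}{(r^2+|z-\zeta|^2)(r^2+|w-\zeta|^2)}.
\]
As $|\K_n|^2$ has total integral $n$, the lemma follows.
\end{proof}

\section{Proof of the main theorems: a boundary representation}\label{sec:main}

As in \cite{ChEs}, we first treat polynomials $g$ and then control the eigenvalues of $T_A$ near $0$ and $1$. The two steps are the two parts of the next proposition.

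\begin{proposition}\label{prop:main}
Let $A$ be a Borel set of locally finite perimeter.
\begin{enumerate}
\item Formula \eqref{eq:szego} holds for $g(\lambda)=\lambda^k(1-\lambda)$, $k=1,2,\dots$
\item Let $p=1$, or let $0<p\le1$ if $\partial A$ satisfies the covering condition of Theorem \ref{thm:szego}. Put $\omega_\eta(s)=\min(s,\eta)^p$. Then
\[
\lim_{\eta\to0}\limsup_{n\to\infty}\frac1{\sqrt n}\tr\omega_\eta\big(\sqrt{T_A(1-T_A)}\big)=0 .
\]
\end{enumerate}
\end{proposition}

It suffices to prove this for bounded sets. Indeed, $u\ge c\log|z|$ outside a large disc $D$ that contains $S^*$. By \eqref{eq:pointwise}, the norm of $T_A-T_{A\cap D}$ is exponentially small in $n$, and so are the differences of the ordered eigenvalues. The functions of $T_A$ in the proposition are H\"older continuous, and $\ell_\pm(A\cap D)=\ell_\pm(A)$. So we may replace $A$ by $A\cap D$, which inherits the hypotheses. Until the proposition is proved, $A$ is bounded.

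We begin with pairs of distant points. For $L\ge0$ define
\begin{align*}
V_{n,L}&=\frac1{\sqrt n}\int_A\int_{A^c}\one_{\{|z-w|>L/\sqrt n\}}|\K_n(z,w)|^2\,dA(w)\,dA(z),\\
G_{n,L}(\zeta)&=\frac1{\sqrt n}\iint_{|z-w|>\max(L/\sqrt n,\,|z-\zeta|/2)}\frac{|\K_n(z,w)|^2}{|z-\zeta|}\,dA(w)\,dA(z).
\end{align*}
Lemma \ref{lem:riesz} and the symmetry of $|\K_n|$ give
\begin{equation}\label{eq:VG}
V_{n,L}\le C\int G_{n,L}\,d\mu_A .
\end{equation}

\begin{lemma}\label{lem:tail}
We have $G_{n,L}(\zeta)\le C$ for all $n,L,\zeta$. If $\zeta$ is void or flat, then $\lim_{L\to\infty}\limsup_{n}G_{n,L}(\zeta)=0$. Consequently
\begin{equation}\label{eq:tail}
V_{n,0}\le C\Hm(\partial_*A),\qquad\lim_{L\to\infty}\limsup_{n\to\infty}V_{n,L}=0 .
\end{equation}
\end{lemma}

\begin{proof}
Consider the part of the integral defining $G_{n,L}$ where $r\le|z-\zeta|<2r$. There $r<2|z-w|$ and $|w-\zeta|<3|z-w|$, so the factor multiplying $|\K_n|^2$ in Lemma \ref{lem:chordal} is at least $\frac15\cdot\frac1{13}$. This part is therefore at most $65/(r\sqrt n)$. Summing over $r=2^jR/\sqrt n$, $j\ge0$, we get for every $R>0$
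\[
G_{n,L}(\zeta)\le\frac{130}R+\frac1{\sqrt n}\int_{|z-\zeta|<R/\sqrt n}\int_{|w-z|>L/\sqrt n}\frac{|\K_n(z,w)|^2}{|z-\zeta|}\,dA(w)\,dA(z).
\]
Recall that $\int|\K_n(z,w)|^2dA(w)=\K_n(z,z)$. By Lemma \ref{lem:pointwise}, the last term is at most $CR$, and it tends to $0$ as $n\to\infty$ if $\zeta$ is void. If $\zeta$ is flat and $\tau=\tau(\zeta)$, it equals
\[
\tau\int_{|z|<\tau R}\Big(\hat\K_n(z,z)-\int_{|w-z|\le\tau L}|\hat\K_n(z,w)|^2\,dA(w)\Big)\frac{dA(z)}{|z|}.
\]
By Lemma \ref{lem:local} this converges to the same expression with $K_{I(\zeta)}$ in place of $\hat\K_n$. That expression tends to $0$ as $L\to\infty$, because $K_{I(\zeta)}$ is the kernel of a projection. Now let $R\to\infty$.

Finally, \eqref{eq:tail} follows from \eqref{eq:VG} and Corollary \ref{cor:typical}, by Fatou's lemma in $n$ and dominated convergence in $L$.
\end{proof}

We turn to pairs of nearby points. Fix $k\ge1$, and let $M_n$ be the kernel of $(P_n\one_A)^{k-1}P_n$, that is,
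\[
M_n(z,w)=\big\langle(P_n\one_A)^{k-1}\K_n(\cdot,w),\K_n(\cdot,z)\big\rangle .
\]
Note that $|M_n(z,w)\K_n(z,w)|\le\K_n(z,z)\K_n(w,w)$. Put
\[
J_{n,L}=\frac1{\sqrt n}\int_A\int_{A^c}\one_{\{|z-w|\le L/\sqrt n\}}M_n(z,w)\overline{\K_n(z,w)}\,dA(w)\,dA(z).
\]

\begin{lemma}\label{lem:near}
For every $L>0$,
\[
\lim_{n\to\infty}J_{n,L}=\int_{\Gamma_A}\tau(\zeta)\,\Lambda_k^{I(\zeta),0}(\tau(\zeta)L)\,d\Hm(\zeta).
\]
\end{lemma}

\begin{proof}
Lemma \ref{lem:slice} gives $J_{n,L}=\int\Psi_n\,d\mu_A$, where
\[
\Psi_n(\zeta)=\frac1{\pi\sqrt n}\int_{|h|\le L/\sqrt n}\int_0^1\Re(h\bar\nu)\one_A(\zeta-th)\,(M_n\overline{\K_n})(\zeta-th,\zeta+(1-t)h)\,dt\,dA(h).
\]
By Lemma \ref{lem:pointwise} we have $|\Psi_n|\le CL^3$, and $\Psi_n\to0$ at void points.

Let $\zeta$ be a point that satisfies \eqref{eq:DG} and is flat with $\nu=\nu(\zeta)$. Put $I=I(\zeta)$ and $\hat A_n=\Phi_n^{-1}(A)$. Define $\hat M_n$ like $M_n$, using $\hat P_n$, $\hat A_n$ and $\hat\K_n$. The factors $c_n$ cancel in $\hat M_n\overline{\hat\K_n}$, so the substitution $h=r_n\nu\xi$ gives
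\[
\Psi_n(\zeta)=\frac\tau\pi\int_{|\xi|\le\tau L}\int_0^1\Re\xi\;\one_{\hat A_n}(-t\xi)\,(\hat M_n\overline{\hat\K_n})(-t\xi,(1-t)\xi)\,dt\,dA(\xi).
\]
By \eqref{eq:DG}, multiplication by $\one_{\hat A_n}$ converges strongly to multiplication by $\one_{\{x<0\}}$. Together with Lemma \ref{lem:local} and \eqref{eq:L2}, this shows that $\hat M_n$ converges pointwise and boundedly to the kernel $M$ of Section \ref{sec:kernels}, with $\delta=0$. Hence
\[
\Psi_n(\zeta)\to\frac\tau\pi\int_{|\xi|\le\tau L,\ \Re\xi>0}\int_0^1\Re\xi\;(M\overline{K_I})(-t\xi,(1-t)\xi)\,dt\,dA(\xi).
\]
Both kernels are invariant under simultaneous vertical translation of their arguments. Substituting first $x=-t\Re\xi$ and then $w=x+\xi$, we see that the limit is $\tau\Lambda_k^{I,0}(\tau L)$. If $\zeta\notin S$, then $I=\{0\}$ and the limit vanishes. The lemma follows from Corollary \ref{cor:typical} and dominated convergence.
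\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}(1)]
By cyclicity of the trace,
\[
\int_A\int_{A^c}M_n\overline{\K_n}=\tr T_A^k(1-T_A),\qquad
\int_A\int_{A^c}|M_n|^2=\tr T_A^{2k-1}(1-T_A)\le\sqrt n\,V_{n,0}.
\]
The Cauchy--Schwarz inequality yields
\[
\Big|\frac1{\sqrt n}\tr T_A^k(1-T_A)-J_{n,L}\Big|\le\sqrt{V_{n,0}V_{n,L}} .
\]
Let $n\to\infty$ and then $L\to\infty$. By \eqref{eq:tail} and Lemmas \ref{lem:near} and \ref{lem:model},
\[
\lim_{n\to\infty}\frac1{\sqrt n}\tr T_A^k(1-T_A)=\int_{\Gamma_A}\frac{\sqrt{2\Delta Q(\zeta)}}{2\pi}\int_{I(\zeta)}E(t)^k(1-E(t))\,dt\,d\Hm(\zeta).
\]
By Corollary \ref{cor:typical} we have $\int_{I(\zeta)}=2\Theta_{S\cap A}(\zeta)\int_{-\infty}^0+\,2\Theta_{S\setminus A}(\zeta)\int_0^\infty$. This gives \eqref{eq:szego}.
\end{proof}

For part (2), consider the Hankel operators $H_f:\mathcal W_n\to L^2$ given by $H_fF=(1-P_n)(fF)$. Since $H_{\one_A}^*H_{\one_A}=T_A(1-T_A)$, we must estimate the singular values $s_1\ge s_2\ge\cdots$ of $H_{\one_A}$. We split $\one_A$ by Vitushkin's localization scheme from rational approximation \cite{Vitushkin}.

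Let $\epsilon=n^{-1/2}$, let $a_j$ run through $\epsilon(\mathbb Z+i\mathbb Z)$, and put $B_j=B(a_j,\epsilon)$ and $m_j=\mu_A(B_j)$. Then $\sum_jm_j\le C$. Take a partition of unity $\chi_j\in C_c^\infty(B_j)$ with $\chi_j\ge0$ and $|\nabla\chi_j|\le C/\epsilon$. Let $\mathcal C$ denote convolution with $1/(\pi z)$, which inverts $\bar\partial$ on compactly supported distributions. Then
\[
\one_A=\sum_{j:\,m_j>0}f_j\quad\text{a.e.},\qquad f_j=\mathcal C(\chi_j\bar\partial\one_A).
\]

\begin{lemma}\label{lem:sv}
For all $j$ and all $k\ge0$ we have $s_{k+1}(H_{f_j})\le C\sqrt n\,m_j2^{-k}$.
\end{lemma}

\begin{proof}
We may assume that $m_j>0$. With $a_{B_j}$ the mean of $\one_A$ on $B_j$, we can write
\[
f_j=\chi_j(\one_A-a_{B_j})-\mathcal C\big((\one_A-a_{B_j})\bar\partial\chi_j\big).
\]
So \eqref{eq:SP} and Young's inequality give $\|f_j\|_{L^2(2B_j)}\le Cm_j$. Outside $B_j$ we have $f_j=\sum_{l\ge1}b_l(z-a_j)^{-l}$ with $|b_l|\le m_j\epsilon^{l-1}$. Let $R_k$ be the sum of the first $k$ terms. Then $|f_j-R_k|\le\sqrt n\,m_j2^{-k}$ outside $2B_j$.

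Let $F=pe^{-nQ/2}\in\mathcal W_n$ have norm $1$, with $p$ divisible by $(z-a_j)^k$. Then $R_kF\in\mathcal W_n$, and hence $\|H_{f_j}F\|\le\|(f_j-R_k)F\|$. If $M\geq0$ bounds $\Delta Q$ on the $5$-neighborhood of $A$, then $|F|^2|z-a_j|^{-2k}e^{nM|z-a_j|^2}$ is subharmonic on $4B_j$. The maximum principle and \eqref{eq:pointwise} give
\[
|F(z)|\le C\sqrt n\,\big(|z-a_j|/4\epsilon\big)^k\qquad\text{on }4B_j .
\]
Thus on $2B_j$ we have $|F|\le C\sqrt n\,2^{-k}$ and
\[
|R_kF|\le C\sqrt n\,\frac{m_j}\epsilon\,4^{-k}\sum_{l=1}^k2^{k-l}\le C\sqrt n\,\frac{m_j}\epsilon\,2^{-k}.
\]
Altogether $\|(f_j-R_k)F\|\le C\sqrt n\,m_j2^{-k}$. The divisibility condition defines a subspace of codimension at most $k$, so the min-max principle completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}(2)]
Rotfel'd's inequality \cite[Theorem IV.2.14]{Bhatia} states that $X\mapsto\sum_i\omega(s_i(X))$ is subadditive whenever $\omega:[0,\infty)\to[0,\infty)$ is concave and $\omega(0)=0$. With Lemma \ref{lem:sv} it gives
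\[
\sum_i\omega_\eta(s_i(H_{\one_A}))\le\sum_j\sum_{k\ge0}\omega_\eta(C\sqrt n\,m_j2^{-k}).
\]
Since $\omega_\eta(s)\le(\eta s)^{p/2}$, any set $J$ of $\mathcal O(\sqrt n)$ indices $j$ contributes at most
\[
C\eta^{p/2}\sum_{j\in J}(1+\sqrt n\,m_j)\le C\eta^{p/2}\sqrt n .
\]
Under the covering condition we can take $J=\{j:m_j>0\}$, and we are done.

In the general case $p=1$, and we take $J=\{j:\mu_A(2B_j)\ge\epsilon\}$, which has $\mathcal O(\sqrt n)$ elements. For $j\notin J$, the disc $B_j$ is contained in $Y_n=\{\zeta:\mu_A(B(\zeta,\epsilon))<\epsilon\}$. By \eqref{eq:DG} we have $\mu_A(B(\zeta,\epsilon))/\epsilon\to2$ for $\mu_A$-a.e.\ $\zeta$, so $\mu_A(Y_n)\to0$. Since $\omega_\eta(s)\le s$, these indices contribute at most $C\sqrt n\,\mu_A(Y_n)=o(\sqrt n)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:szego}]
By Proposition \ref{prop:main}(1), formula \eqref{eq:szego} holds when $g(\lambda)/(\lambda(1-\lambda))$ is a polynomial. Since $\tr T_A(1-T_A)=\mathcal O(\sqrt n)$, the Weierstrass theorem extends it to the case where this quotient is continuous on $[0,1]$. For general $g$ we may assume that $p=2\alpha\le1$. Write $g=g_1+g_2$, where $g_1$ is continuous and vanishes near $0$ and $1$, and $|g_2(\lambda)|\le C\omega_\eta(\sqrt{\lambda(1-\lambda)})$. The formula holds for $g_1$. As $\eta\to0$, the contribution of $g_2$ tends to zero on the left by Proposition \ref{prop:main}(2), and on the right by dominated convergence.
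\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:var}]
The claim about $\Theta_S=\Theta_{S\cap A}+\Theta_{S\setminus A}$ is contained in Corollary \ref{cor:typical}. Formula \eqref{eq:main} is \eqref{eq:szego} for $g(\lambda)=\lambda(1-\lambda)$, since by \eqref{eq:const} both integrals over $t$ equal $1/(2\sqrt{2\pi})$.

For the last statement we argue in the manner of Bourgain, Brezis and Mironescu \cite{BoBrMi}. Let $X$ be a compact subset of $\Omega=\mathring S\cap\{\Delta Q>0\}$. Lemma \ref{lem:local} applies with $I=\R$ to every convergent sequence in $X$, and $|K_\R(z,w)|=\frac12e^{-|z-w|^2/4}$. By compactness, $|\K_n(z,w)|\ge cn$ for $z\in X$, $|z-w|\le n^{-1/2}$ and large $n$. Let $\phi_n$ be a standard mollification of $\one_A$ at scale $n^{-1/2}$. Then
\[
\int_X|\nabla\phi_n|\,dA\le Cn^{3/2}\int_X\int_{|w-z|\le n^{-1/2}}|\one_A(w)-\one_A(z)|\,dA(w)\,dA(z)\le C\,\frac{\Var N_A^{(n)}}{\sqrt n}.
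\]
If the right side is bounded along a subsequence, then lower semicontinuity of the total variation shows that $A$ has locally finite perimeter in $\Omega$.
\end{proof}

\begin{remark}\label{rem:rate}
It is suggested in \cite{MMO} that the error in \eqref{eq:MMO} may be $\mathcal O(n^{-1/2})$ or $\mathcal O(n^{-1/2}\log n)$. This requires more than finite perimeter. Let $Q=|z|^2$, write $V(A)$ for the right side of \eqref{eq:MMO}, and let $\varepsilon_n\to0$ be given. We construct increasing sets $A_k$, each a finite union of discs with disjoint closures in $B(0,\frac12)$.

Given $A_k$, choose $n_k>n_{k-1}$ with $\varepsilon_{n_k}\le2^{-k}$ and $n_k^{-1/2}\Var N_{A_k}^{(n_k)}\le V(A_k)+2^{-k}$. Then add many small discs, of total $dA$-measure at most $2^{-k-1}/n_k$, so that $V(A_{k+1})=V(A_k)+3\cdot2^{-k}$. The set $A=\bigcup A_k$ has finite perimeter, and $V(A)=\lim V(A_k)$. By \eqref{eq:var} and the bound $\K_n(z,z)\le n$,
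\[
\Var N_A^{(n_k)}\le\Var N_{A_k}^{(n_k)}+\mathbb EN_{A\setminus A_k}^{(n_k)}\le\Var N_{A_k}^{(n_k)}+2^{-k}.
\]
Hence $V(A)-n^{-1/2}\Var N_A^{(n)}\ge\varepsilon_n$ for every $n=n_k$. Arbitrarily slow convergence of the eigenvalue profile in the Fock space was shown in \cite{CaGu}.
\end{remark}

\section{Proof of the dilation theorem}\label{sec:edge}

\begin{proof}[Proof of Theorem \ref{thm:edge}]
It suffices to compute the limit for $A_n=A_n(\delta_n)$, where $\delta_n\to\delta$. Every $\zeta\in\partial S$ satisfies \eqref{eq:tangent} with the outer normal $\nu(\zeta)$. So it is flat, and $I(\zeta)=I:=(-\infty,0]$ by Lemma \ref{lem:blowup}. Choose $L_0>0$ such that $A_n$ and $S$ agree outside $X_n=\{z:\dist(z,\partial S)\le L_0/\sqrt n\}$. For $L\ge L_0$, define $V_{n,L}$ and $J_{n,L}$ as in Section \ref{sec:main}, with $k=1$ and with $A_n$ in place of $A$. Then
\[
n^{-1/2}\Var N_{A_n}^{(n)}=V_{n,L}+J_{n,L}.
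\]

To estimate the first term, note that
\[
|\one_{A_n}(z)-\one_{A_n}(w)|\le|\one_S(z)-\one_S(w)|+\one_{X_n}(z)+\one_{X_n}(w).
\]
Let $\mathcal R$ be the potential of Lemma \ref{lem:riesz} for the set $S$. If $z\in X_n$ and $n$ is large, then $\partial S$ has length at least $2L_0/\sqrt n$ in $B(z,2L_0/\sqrt n)$, so $\mathcal R(z,2L_0/\sqrt n)\ge1$. Hence the bound of Lemma \ref{lem:riesz}, with this $\mathcal R$, holds for $\one_{A_n}$ whenever $|z-w|>L/\sqrt n$. It follows that $V_{n,L}\le C\int_{\partial S}G_{n,L}\,d\Hm$, and Lemma \ref{lem:tail} gives $\lim_L\limsup_nV_{n,L}=0$.

In $J_{n,L}$ the point $z$ lies within $(L+L_0)/\sqrt n$ of $\partial S$. We use normal coordinates $z=\zeta+r_n(\zeta)\nu(\zeta)x$, in which
\[
dA(z)=\frac{1+o(1)}\pi\,r_n(\zeta)\,dx\,d\Hm(\zeta)
\]
uniformly. For each $\zeta$ we rescale $w$ by the map $\Phi_n$ centered at $\zeta$. This gives
\[
J_{n,L}=(1+o(1))\int_{\partial S}\frac\tau\pi\int_{-\tau(L+L_0)}^{\delta_n}\int_{\Phi_n(w)\notin A_n,\ |w-x|\le\tau L}|\hat\K_n(x,w)|^2\,dA(w)\,dx\,d\Hm(\zeta).
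\]
Since $\Delta Q$ is continuous, $\one_{A_n}\circ\Phi_n\to\one_{\{\Re w<\delta\}}$ off the line $\Re w=\delta$. By Lemma \ref{lem:local}, \eqref{eq:pointwise} and dominated convergence, $J_{n,L}\to\int_{\partial S}\tau\Lambda_1^{I,\delta}(\tau L)\,d\Hm$. Finally we let $L\to\infty$ and apply Lemma \ref{lem:model}:
\[
\lim_{n\to\infty}\frac{\Var N_{A_n}^{(n)}}{\sqrt n}=\int_{\partial S}\frac{\sqrt{2\Delta Q}}{2\pi}\,d\Hm\int_{-\infty}^0E(t-\delta)\big(1-E(t-\delta)\big)\,dt .
\]
As $1-E(t)=E(-t)$, this is the stated formula.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AkByEb} G. Akemann, S.-S. Byun and M. Ebke, \emph{Universality of the number variance in rotational invariant two-dimensional Coulomb gases}, J. Stat. Phys. 190 (2023), article 9.

\bibitem{AkDuMo} G. Akemann, M. Duits and L. D. Molag, \emph{Fluctuations in various regimes of non-Hermiticity and a holographic principle}, preprint (2024).

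\bibitem{AmFuPa} L. Ambrosio, N. Fusco and D. Pallara, \emph{Functions of Bounded Variation and Free Discontinuity Problems}, Oxford University Press, 2000.

\bibitem{AHM} Y. Ameur, H. Hedenmalm and N. Makarov, \emph{Berezin transform in polynomial Bergman spaces}, Comm. Pure Appl. Math. 63 (2010).

\bibitem{AKM} Y. Ameur, N.-G. Kang and N. Makarov, \emph{Rescaling Ward identities in the random normal matrix model}, Constr. Approx. 50 (2019).

\bibitem{AKMW} Y. Ameur, N.-G. Kang, N. Makarov and A. Wennman, \emph{Scaling limits of random normal matrix processes at singular boundary points}, J. Funct. Anal. 278 (2020).

\bibitem{Apredoaei} R. Apredoaei, \emph{Asymptotics for Toeplitz operators with symbol an indicator function}, arXiv:2606.24503.

\bibitem{Bargmann} V. Bargmann, \emph{On a Hilbert space of analytic functions and an associated integral transform}, Comm. Pure Appl. Math. 14 (1961).

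\bibitem{Berman} R. J. Berman, \emph{Determinantal point processes and fermions on polarized complex manifolds: bulk universality}, in Algebraic and Analytic Microlocal Analysis, Springer, 2018.

\bibitem{Bhatia} R. Bhatia, \emph{Matrix Analysis}, Springer, 1997.

\bibitem{Blank} I. Blank, \emph{Sharp results for the regularity and stability of the free boundary in the obstacle problem}, Indiana Univ. Math. J. 50 (2001).

\bibitem{BoBrMi} J. Bourgain, H. Brezis and P. Mironescu, \emph{Another look at Sobolev spaces}, in Optimal Control and Partial Differential Equations, IOS Press, 2001.

\bibitem{Caffarelli} L. A. Caffarelli, \emph{The obstacle problem revisited}, J. Fourier Anal. Appl. 4 (1998).

\bibitem{CaGu} T. Camper and S. Guan, \emph{On uniform plunge profiles for time-frequency localization operators}, arXiv:2612.09514.

\bibitem{ChEs} L. Charles and B. Estienne, \emph{Entanglement entropy and Berezin--Toeplitz operators}, Comm. Math. Phys. 376 (2020).

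\bibitem{Charlier} C. Charlier, \emph{Asymptotics of determinants with a rotation-invariant weight and discontinuities along circles}, Adv. Math. 408 (2022).

\bibitem{CrWe} J. Cronvall and A. Wennman, \emph{A direct approach to soft and hard edge universality for random normal matrices}, arXiv:2511.18628.

\bibitem{FeLa} M. Fenzl and G. Lambert, \emph{Precise deviations for disk counting statistics of invariant determinantal processes}, Int. Math. Res. Not. (2022), 7420--7494.

\bibitem{Finski} S. Finski, \emph{On the localization of the Bergman kernel and applications to Toeplitz theory}, arXiv:2508.03416.

\bibitem{HeMa} H. Hedenmalm and N. Makarov, \emph{Coulomb gas ensembles and Laplacian growth}, Proc. London Math. Soc. 106 (2013).

\bibitem{HeWe} H. Hedenmalm and A. Wennman, \emph{Planar orthogonal polynomials and boundary universality in the random normal matrix model}, Acta Math. 227 (2021).

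\bibitem{Hormander} L. H\"ormander, \emph{Notions of Convexity}, Birkh\"auser, 1994.

\bibitem{HKPV} J. B. Hough, M. Krishnapur, Y. Peres and B. Vir\'ag, \emph{Determinantal processes and independence}, Probab. Surv. 3 (2006).

\bibitem{LMS} B. Lacroix-A-Chez-Toine, S. N. Majumdar and G. Schehr, \emph{Rotating trapped fermions in two dimensions and the complex Ginibre ensemble}, Phys. Rev. A 99 (2019), 021602.

\bibitem{LSS} H. Leschke, A. V. Sobolev and W. Spitzer, \emph{Asymptotic growth of the local ground-state entropy of the ideal Fermi gas in a constant magnetic field}, Comm. Math. Phys. 381 (2021).

\bibitem{LeMaOC} M. Levi, J. Marzo and J. Ortega-Cerd\`a, \emph{Linear statistics of determinantal point processes and norm representations}, Int. Math. Res. Not. (2024).

\bibitem{Lin} Z. Lin, \emph{Nonlocal energy functionals and determinantal point processes on non-smooth domains}, Math. Z. (2024).

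\bibitem{MMO} J. Marzo, L. D. Molag and J. Ortega-Cerd\`a, \emph{Universality for fluctuations of counting statistics of random normal matrices}, J. London Math. Soc. (2026), doi:10.1112/jlms.70462; arXiv:2508.04386.

\bibitem{Molag} L. D. Molag, \emph{A pluricomplex error-function kernel at the edge of polynomial Bergman kernels}, arXiv:2604.04661.

\bibitem{Oldfield} J. P. Oldfield, \emph{Two-term Szeg\H{o} theorem for generalised anti-Wick operators}, J. Spectr. Theory 5 (2015).

\bibitem{PSU} A. Petrosyan, H. Shahgholian and N. Uraltseva, \emph{Regularity of Free Boundaries in Obstacle-Type Problems}, Amer. Math. Soc., 2012.

\bibitem{Rider} B. Rider, \emph{Deviations from the circular law}, Probab. Theory Related Fields 130 (2004).

\bibitem{SaTo} E. B. Saff and V. Totik, \emph{Logarithmic Potentials with External Fields}, Springer, 1997.

\bibitem{Vitushkin} A. G. Vitushkin, \emph{The analytic capacity of sets in problems of approximation theory}, Russian Math. Surveys 22 (1967).

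\end{thebibliography}

\end{document}
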